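\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbf{C}}}
\newcommand{\QQ}{{\mathbf{Q}}}
\newcommand{\Qb}{{\overline{\mathbf{Q}}}}
\newcommand{\ZZ}{{\mathbf{Z}}}
\newcommand{\PP}{{\mathbf{P}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cW}{{\mathcal{W}}}
\newcommand{\bth}{{\bar\theta}}
\newcommand{\bal}{{\bar\alpha}}
\newcommand{\bla}{{\bar\lambda}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\symb}{symb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
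\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[Honda's inequality]{Honda's inequality for abelian varieties over abelian extensions of a rational function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a complex abelian variety without isogeny factors defined over $\Qb$. We prove that the Mordell-Weil rank of $A$ over a finite abelian extension of $\CC(x)$ is at most a constant times the degree of the extension. The constant depends only on the dimension of $A$; in particular it is independent of the ramification. More precisely, we bound the multiplicity of each character in the Mordell-Weil group. We reduce this to a problem on the partial differential equations satisfied by abelian integrals on a family of cyclic covers of the line.
\end{abstract}
\subjclass{11G10 (primary); 14D07, 14H40 (secondary)}
\maketitle

\section{Introduction}\label{secInt}

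All varieties in this paper are complex unless stated otherwise. Let $A$ be an abelian variety of dimension $g$ and let $F$ be a finite extension of $\CC(x)$, i.e., the function field of a curve $C$ with a finite morphism to $\PP^1$. We study the Mordell-Weil group
\[ A(F)/A(\CC)=\Hom(J(C),A).\]

Honda \cite{Hon} conjectured that the rank of an abelian variety over a number field grows at most linearly with the degree of a field extension (see \cite{Pas} for a recent discussion). The geometric version asks whether the rank of $A(F)/A(\CC)$ is at most a constant times $[F:\CC(x)]$. The standard estimate is $4g$ times the genus of $C$. This grows with the number of branch points, and the problem is to remove that dependence. Already in degree two one is asking whether the quadratic twists of $A$ over $\CC(x)$ have bounded rank.

We call $A$ \emph{transcendental} if no non-zero abelian subvariety of $A$ is isogenous to an abelian variety defined over $\Qb$. For an elliptic curve this means $j\notin\Qb$. Among the simple abelian varieties it excludes only countably many. We solve the problem for transcendental $A$ and all abelian extensions.

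\begin{theorem}\label{thmMain}
For each $g$ there is a constant $c(g)$ with the following property. Let $A$ be a transcendental abelian variety of dimension $g$ and let $F/\CC(x)$ be a finite Galois extension with abelian group $G$. Then every character of $G$ has multiplicity at most $c(g)$ in $(A(F)/A(\CC))\otimes\CC$. In particular,
\[ \rank A(F)/A(\CC)\leq c(g)\,[F:\CC(x)].\]
\end{theorem}

There is no hypothesis on the order of the character, on the branch points or on the endomorphisms of $A$.

We sketch the argument. Since $A$ is transcendental, the pair $(A,C)$ moves in a one-parameter family. A character of large multiplicity gives many abelian integrals, which are functions of $x$ and of the parameter. By counting coefficients one finds partial differential equations that all these integrals satisfy. We show that almost all branch points move along characteristics of this system, and that there are exactly two characteristic directions. In this situation the system is governed by a Riccati equation and has an explicit family of singular solutions. Their singularities force the symbols of certain operators to have more zeros than their degrees allow.

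A geometric consequence is the following (see Section~\ref{secApp}).

\begin{corollary}\label{corRat}
Let $A$ be a simple transcendental abelian variety of dimension $g$, and let a finite abelian group $G$ act on $A^r$. If an irreducible curve in $A^r$ has rational image in $A^r/G$, then it lies in a translate of an abelian subvariety of dimension at most $g\,c(g)\,\#G$.
\end{corollary}

\begin{remark}
The proof is by contradiction and we do not compute $c(g)$. It says nothing about non-abelian extensions or about abelian varieties over $\Qb$. For instance it does not apply to elliptic curves with $j=0$, where Lee and Zhang \cite{LZ} recently found a twist of rank $76$ over $\CC(x)$.
\end{remark}

For elliptic curves, quadratic twists with several independent points have been constructed by Mestre \cite{Mes}, Rubin-Silverberg \cite{RS}, Kuwata \cite{Kuw} and Paulhus \cite{Pau}. The closest upper bounds that are independent of the genus concern abelian varieties with many moduli. Pirola \cite{Pir} showed that a very general abelian variety of dimension at least three contains no hyperelliptic curve. Im, Larsen and Zhan \cite{ILZ} showed that a rational curve on the Kummer variety of a very general product of at least seven elliptic curves projects trivially to some factor. In our situation the relevant variety is $A^r$, which may have a single modulus however large $r$ is. The results of Kukulies \cite{Kuk} and Chen-Lu-Zuo \cite{CLZ} on decomposable Jacobians impose conditions on the whole Jacobian, whereas for us $A^r$ can be an arbitrarily small part of it. The recent paper \cite{Unr} bounds ranks in unramified abelian extensions of a fixed function field, where no branch locus varies.

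Several tools in the proof are classical. Applying the Picard-Fuchs operator to an incomplete integral is due to Manin \cite{Man}. The construction of operators by counting follows Siegel's method, the use of small functions is borrowed from Nevanlinna theory, and Lemma~\ref{lemConv} is a Pl\"ucker formula. The functions in Section~\ref{secSing} are the product solutions of the Euler-Poisson-Darboux equation \cite{Dar}.

The paper has three parts. In Section~\ref{secSetup} we restate Theorem~\ref{thmMain} in terms of local systems. In Section~\ref{secCount} we construct the differential equations, and in Section~\ref{secChar} we determine their characteristics. Sections~\ref{secRic} and~\ref{secExp} derive the Riccati equation. In Sections~\ref{secSing} and~\ref{secEnd} we study its singular solutions and finish the proof. Section~\ref{secApp} contains applications.

\part{Abelian integrals and differential equations}

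\section{Set-up}\label{secSetup}

We fix $g$ once and for all.

\begin{definition}
A \emph{datum} consists of
\begin{enumerate}
\item a smooth connected curve $B$ and an abelian scheme over $B$ of relative dimension at most $g$, whose first cohomology with complex coefficients we denote by $H_A$;
\item a non-unitary direct summand $W$ of the local system $H_A$, which remains irreducible on every finite cover of $B$;
\item a family $\cC\to\PP^1\times B$ of smooth connected cyclic covers of some degree $N$, branched along $d$ disjoint sections $x=x_i$ and not over $\infty$;
\item a faithful character $\chi$ of the covering group and an embedding of local systems $W^{\oplus r}\to H_\chi$, where $H_\chi$ is the $\chi$-part of the first cohomology of the fibers of $\cC\to B$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thmDatum}
The number $r$ in a datum is bounded in terms of $g$.
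\end{theorem}

\begin{proof}[Proof that Theorem~\ref{thmDatum} implies Theorem~\ref{thmMain}]
We may assume that $A$ is simple and, after passing to a subfield of $F$, that the character is faithful. We choose $x$ such that $\infty$ is not a branch point. Spread out $A$, the cover $C\to\PP^1$ and generators of $\Hom(J(C),A)$ over a smooth variety over $\Qb$, and extend scalars to $\CC$. After a finite \'etale base change the monodromy group of $H_A$ has connected Zariski closure. There are no monodromy invariants in $H_A$. Otherwise, by the theorem of the fixed part \cite[\S4]{DelH}, the simple abelian variety $A$ would be constant in this family and hence defined over $\Qb$.

Restrict to a curve $B$ whose fundamental group surjects onto that of the base. The local systems involved are semisimple \cite[\S4.2]{DelH}, and $\Hom(J(C),A)\otimes\CC$ embeds equivariantly in $\bigoplus_\chi\Hom(H_A,H_\chi)$. So it suffices to bound $\dim\Hom(W,H_\chi)$ for each irreducible summand $W$ of $H_A$. This number is unchanged if we apply an automorphism of $\CC$ to both $W$ and $\chi$. If all conjugates of $W$ were unitary, then their isotypic components would add up to a unitary local system containing a lattice. This would have finite, hence trivial, monodromy. So we may assume that $W$ is not unitary, and we obtain a datum.
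\end{proof}

Consider a datum and let $m=\rank W\leq 2g$. There are $a_1,\dots,a_d\in(0,1)\cap\frac1N\ZZ$, with integral sum $n$, such that the holomorphic forms in $H_\chi$ are
\[ P(x)\prod_i(x-x_i)^{a_i-1}dx,\qquad \deg P\leq d-n-2.\]
Replacing $(W,\chi)$ by its complex conjugate replaces $a_i$ by $1-a_i$. Hence we may and do assume that
\begin{equation}\label{eqnHalf} 2n\geq d.\end{equation}
Note also that $d\geq r$.

By \cite[Proposition 1.13]{DelF}, $W$ underlies a polarized complex variation of Hodge structure, unique up to a shift, and $\Hom(W,H_\chi)$ has a Hodge grading for which $W\otimes\Hom(W,H_\chi)\to H_\chi$ is a morphism. Since $W$ is not unitary, both types $(1,0)$ and $(0,1)$ occur in it. There is then no room for a shift, so each of our $r$ maps $W\to H_\chi$ preserves Hodge types.

Let $k$ be an algebraic closure of $\CC(B)$, let $\partial$ be a non-zero derivation of $\CC(B)$ over $\CC$, extended to $k$, and let $K=k(x)$ with $\partial x=0$. We write $\dot x_i=\partial x_i$. Any finite set of elements of $k$ is regarded as a set of holomorphic functions on a small disc. The Gauss-Manin connection is regular, so $W$ and the maps $W\to H_\chi$ are algebraic.

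Choose a non-zero rational section of $W^{1,0}$. Its images are holomorphic forms $\eta_1,\dots,\eta_r$, which are linearly independent over $k$. Let $L(\partial)$ be the monic Picard-Fuchs operator of this section. It has order $m$ and is irreducible over $k$. We call the solutions $\omega$ of $L$ \emph{periods}, and vectors of $r$ such solutions \emph{period vectors}. Define
\[ u=\Big(\int\eta_1,\dots,\int\eta_r\Big),\qquad \psi=\prod_i(x-x_i)^{-a_i},\qquad w=\psi u,\]
where the integrals start at a ramification point.

\begin{lemma}\label{lemInt}
\begin{enumerate}
\item Analytic continuation along a loop in the $x$-line changes $w$ by $\psi$ times a period vector. At $\infty$ the vector $w$ is holomorphic and vanishes to order at least $n$.
\item Let $y=x-x_i$. Then $u=\pi+y^{a_i}z$, with $\pi$ a period vector and $z\in k[[y]]^r$.
\item The entries of $z$ are linearly independent over every finite extension of $K$ contained in $k((y))$.
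\end{enumerate}
\end{lemma}
\begin{proof}
The character $\chi$ is non-trivial on the stabilizer of each ramification point. Hence $H_\chi$ does not change if we take cohomology relative to these points. So the integral of $\eta_j$ between two ramification points is a constant linear combination of integrals over closed cycles, i.e., a period. This gives (1) and (2).

For (3), suppose that $\ell\cdot(u-\pi)=0$, where $\ell$ is a vector of algebraic functions. Fix a general fiber $C$ of $\cC$ and a general value of $x$. Continuing the relation along loops on which $\ell$ is single-valued, we find that the holomorphic form $\sum\ell_j(x)\eta_j$ has zero integral over a subgroup of finite index of $H_1(C,\ZZ)$. Hence $\ell=0$.
\end{proof}

\section{Counting differential operators}\label{secCount}

Let $\cD=K[\partial_x,\partial]$ and let $\cD_l$ be the space of operators of order at most $l$. The principal symbol $\symb R$ of an operator $R$ is a binary form in variables $\xi,\tau$ corresponding to $\partial_x,\partial$. We denote by $\cD_l(M)\subset\cD_l$ the $k$-vector space of operators whose coefficients are polynomials in $x$ of degree at most $M$.

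For $R\in\cD$ there are unique operators $R^{[0]},\dots,R^{[m-1]}$ such that
\[ R(\omega\Phi)=\sum_{j=0}^{m-1}(\partial^j\omega)\,R^{[j]}\Phi\]
for all periods $\omega$ and all functions $\Phi$. If $R$ has order $l$, then by Leibniz' rule $R^{[j]}$ has order at most $l-j$, and its part of order $l-j$ is $\frac1{j!}\partial_\tau^j\symb R$. Define left ideals
\[ \cA=\{R\colon R(\omega\psi)=0\mbox{ for all periods }\omega\},\qquad \cN=\{R\in\cA\colon Rw=0\}.\]
An operator $R$ lies in $\cA$ if and only if $R^{[j]}\psi=0$ for all $j$. We have $\cA=\psi(\cD\partial_x+\cD L)\psi^{-1}$. Set $\rho_l=\dim_K\cD_l/(\cN\cap\cD_l)$.

We will often use the following observation.
\begin{quote}
$(*)$ Given an $s$-dimensional subspace of $K^t$, the $k$-dimension of the space of its polynomial vectors of degree at most $M$ increases by at most $s$ when $M$ increases by one. In particular it is at most $s(M+1)$.
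\end{quote}

\begin{lemma}\label{lemCount}
If $R\in\cA\cap\cD_l(M)$, then $Rw$ is a vector of polynomials in $k[x]$ of degree at most $M-n$. For $M<n$ the codimension of $\cN\cap\cD_l(M)$ in $\cD_l(M)$ is at most $m(M+1+ld)$. Moreover, $\rho_l\leq m(2l+1)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lemInt}, $Rw$ is single-valued, it is holomorphic at each $x_i$ with Taylor coefficients in $k$, and it is $O(x^{M-n})$ at infinity. This proves the first statement. It follows that $\cA$ and $\cN$ have the same intersection with $\cD_l(M)$ if $M<n$.

For any $R\in\cD_l(M)$, the function $\psi^{-1}\prod(x-x_i)^lR^{[j]}\psi$ is a polynomial of degree at most $M+ld$. This gives the bound for the codimension. For $M=n-1$ we get $n\rho_l\leq m(n+ld)$ from $(*)$, and we apply (\ref{eqnHalf}).
\end{proof}

\emph{From now on until the end of Section~\ref{secEnd} we assume that Theorem~\ref{thmDatum} is false.} Choose a sequence of data with constant $m$ and with $r\to\infty$, and a non-principal ultrafilter on the index set. Every object will be a sequence of objects, one for each datum, and statements and limits are meant along the ultrafilter. Thus $K$ now denotes the ultraproduct of the fields $k(x)$, and $\cD$, $\cA$, $\cN$ consist of sequences of operators of bounded order. Orders of operators are always ordinary integers, whereas $r$, $d$, $n$, $N$ and degrees in $x$ may be unbounded.

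The symbols of the elements of $\cN$ span a non-zero homogeneous ideal of $K[\xi,\tau]$. Let $\sigma$ be its greatest common divisor. In all large degrees the ideal consists of all multiples of $\sigma$. Hence
\begin{equation}\label{eqnRho} \rho_l=l\deg\sigma+\mbox{constant}\quad(l\gg0),\qquad \deg\sigma\leq2m.\end{equation}
We scale $\sigma$ and its factors such that their coefficients are coprime polynomials in $x$. The \emph{height} of such a form is the maximal degree of its coefficients. By Gauss' lemma heights are additive. Let $e$ be the height of $\sigma$.

\begin{lemma}\label{lemHeight}
We have $e=o(d)$.
\end{lemma}
\begin{proof}
We have $\dim\cD_l(M)=\binom{l+2}2(M+1)$. For large $l$ and $M=\lceil5md/l\rceil$, Lemma~\ref{lemCount} yields a non-zero element of $\cN\cap\cD_l(M)$. Its symbol is divisible by $\sigma$, so $e\leq M$.
\end{proof}

Let $\Sigma\to\PP^1_k$ be the smooth projective curve obtained by adjoining to $K$ a root $\phi$ of $\sigma(1,-\phi)=0$. It has $O(e+1)$ ramification points, and $\phi$ has degree at most $e$. A rational function on $\Sigma$ is called \emph{small} if its degree is $o(d)$. The small functions form a field, which is stable under $\partial_x$ and $\partial$ and is algebraically closed in the function field of $\Sigma$. \emph{Almost all} points of a set means all but $o(d)$ of them, and a set is \emph{large} if its cardinality is not $o(d)$. A small function that vanishes on a large set is zero.

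\section{The motion of the branch points}\label{secChar}

Let $I_l\subset K^r$ be the space of all $Rw$ with $R\in\cA\cap\cD_l$. By Lemma~\ref{lemCount} it is spanned by polynomial vectors of degree $O(d)$. We identify a subspace of the generic fiber of $\cO^r$ with the subbundle that it defines. Both $\partial_x$ and $\partial$ map $I_l$ to $I_{l+1}$. For large $l$ the generic fiber of $I_l/I_{l-1}$ is the part of degree $l$ of $K[\xi,\tau]/(\sigma)$.

\begin{lemma}\label{lemConv}
Let $J_0\subset J_1\subset\cdots$ be subbundles of $\cO_\Sigma^r$, each of bounded rank, such that $J_0$ and $J_1$ have degree $O(d)$. Let $\theta$ be a linear combination of $\partial_x$ and $\partial$ with small coefficients. Assume that, at the generic point, $\theta$ maps $J_s$ to $J_{s+1}$ and induces isomorphisms $J_s/J_{s-1}\to J_{s+1}/J_s$. Let $Z_s$ be the number of zeros of the determinant of this map. Then $\sum_s\lim Z_s/d$ converges.
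\end{lemma}
\begin{proof}
Let $\delta_s=\lim\deg(J_s/J_{s-1})/d$. The determinant has $o(d)$ poles, so $\delta_{s+1}=\delta_s+\lim Z_s/d$. Since $\deg J_s\leq0$, the partial sums of the non-decreasing sequence $\delta_s$ are bounded above. Hence $\delta_s\leq0$ for all $s$, and the series is bounded by $-\delta_1$.
\end{proof}

The next lemma is local at a branch point. Put $y=x-x_i$, $\cO=k[[y]]$ and $\theta_i=\partial+\dot x_i\partial_x$. Then $\theta_iy=0$, and $\theta_i$ commutes with $\partial_y=\partial_x$.

\begin{lemma}\label{lemLoc}
Let $\theta=\theta_i+by\partial_y$ with $b\in\cO$. Let $J_0\subset\dots\subset J_{s+m+1}$ be subbundles of $\cO^r$ of rank less than $r$, which contain $I_m$ and are defined over a finite extension of $K$. Assume that $\theta J_t\subset J_{t+1}$ and that the induced maps $J_t/J_{t-1}\to J_{t+1}/J_t$ are isomorphisms for $1\leq t\leq s+m$. Then the image of $\partial_yJ_0$ in $\cO^r/J_s$ spans a module of rank at least $m$.
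\end{lemma}
\begin{proof}
Let $z$ be as in Lemma~\ref{lemInt}. Let $\cW$ be the irreducible module $k[\theta_i]/k[\theta_i]L(\theta_i)$. We represent its elements $p$ by operators of order less than $m$. The operators $L(\theta_i)$ and $\partial_yp$ kill the periods and have order at most $m$. Applying them to $u$ gives
\begin{equation}\label{eqnLoc} L(\theta_i)z\in J_0,\qquad (y\partial_y+a_i)pz\in J_0.\end{equation}
Hence, with $\theta_ip$ computed in $\cW$,
\begin{equation}\label{eqnTheta} \theta(pz)\equiv(\theta_ip)z-a_ib\,pz \pmod{J_0}.\end{equation}

Let $\kappa_t$ be the largest integer such that $\cW z\subset J_t+y^{\kappa_t}\cO^r$. It exists by Lemma~\ref{lemInt}(3). Let $1\leq t\leq s+m$ and write $pz=j+y^{\kappa_t}v$ with $j\in J_t$. By (\ref{eqnTheta}) we have $\theta j\in J_t+y^{\kappa_t}\cO^r$. So the class of $\theta j$ in $J_{t+1}/J_t$ is divisible by $y^{\kappa_t}$, and the same holds for the class of $j$ in $J_t/J_{t-1}$. This shows $\kappa_{t-1}=\kappa_t$. Let $\kappa$ be the common value.

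For $t\leq s+m$ consider the proper subspace
\[ \cW_t=\{p\in\cW\colon pz\in J_t+y^{\kappa+1}\cO^r\}.\]
By (\ref{eqnTheta}) we have $\cW_t+\theta_i\cW_t\subset\cW_{t+1}$. Since $\cW$ is irreducible, $\cW_t\neq0$ implies $\cW_{t+1}\neq\cW_t$. As $\dim\cW=m$, it follows that $\cW_s=0$.

Let $p$ run through a basis of $\cW$ and write $pz=j+y^\kappa v$ with $j\in J_0$. We have just shown that the $m$ vectors $v$ are independent modulo $J_s+y\cO^r$. Since $\kappa+a_i\neq0$, so are the vectors $(\kappa+a_i)v+y\partial_yv$. By (\ref{eqnLoc}), their products with $y^\kappa$ lie in $J_0+y\partial_yJ_0$.
\end{proof}

We say that a factor $\sigma_1$ of $\sigma$ \emph{carries} $x_i$ if $\sigma_1(1,-\dot x_i)$ vanishes at $x=x_i$. The factor $\xi$ carries no point.

\begin{proposition}\label{prpChar}
The form $\sigma$ carries almost all $x_i$. An irreducible factor that carries a large set of points has multiplicity at least $m$ in $\sigma$.
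\end{proposition}
\begin{proof}
For large $l$, the determinant of
\[ s\partial_x+t\partial\colon I_l/I_{l-1}\to I_{l+1}/I_l\qquad(s,t\in k)\]
equals $q_l(x)\sigma(t,-s)$ on the affine line, for some non-zero polynomial $q_l$. Apply Lemma~\ref{lemConv} on $\PP^1$ with general $s,t$. Given $\delta>0$, we find $l\geq m$ such that $q_{l+1}\cdots q_{l+m+1}$ has at most $\delta d$ zeros. Suppose that $x_i$ is not one of them and is not carried by $\sigma$. Then Lemma~\ref{lemLoc} applies with $\theta=\theta_i$, $J_t=I_{l+t}$ and $s=1$. This contradicts $\partial_yI_l\subset I_{l+1}$, and proves the first statement.

Let $\sigma_1$ be an irreducible factor of multiplicity $\mu$ that carries a large set. Choose $\phi$ with $\sigma_1(1,-\phi)=0$, and put $K'=K(\phi)$ and $\theta=\partial+\phi\partial_x$. There is a large set of unramified points of $\Sigma$ which lie over some $x_i$ and at which $\phi$ takes the value $\dot x_i$. At these points $\theta$ has the shape required in Lemma~\ref{lemLoc}.

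Fix a large $l$ and set $J_t=\sum_{j\leq t}K'\theta^jI_l$. The maps $\theta\colon J_t/J_{t-1}\to J_{t+1}/J_t$ are generically surjective, hence generically bijective for large $t$. The union of the $J_t$ is
\[ J=\psi\Big(K'[\theta]L(\theta)u+\sum_{j=1}^lK'[\theta]\partial_x^ju\Big).\]
We claim that $\dim_{K'}(J+\partial_xJ)/J\leq\mu$. There is an operator of order $l$ with symbol $\xi^{l-\deg\sigma}\sigma$ that kills $u$ and the periods. Write it as $\sum_{j\leq j_0}R_j(\theta)\partial_x^j$ with $R_{j_0}\neq0$. The symbol shows that $j_0\geq l-\mu$, so $R_{j_0}$ has order at most $\mu$. Multiply on the left by $\partial_x^{l+1-j_0}$ and use $[\partial_x,\theta]=(\partial_x\phi)\partial_x$. The term without $\partial_x$ in the result kills the periods, so it lies in $K'[\theta]L(\theta)$. We obtain a non-zero $R'(\theta)$ of order at most $\mu$ with $\psi R'(\theta)\partial_x^{l+1}u\in J$. Since $\partial_xJ\subset J+\psi K'[\theta]\partial_x^{l+1}u$, the claim follows.

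By Lemma~\ref{lemConv} we can choose $t_0$ such that any finite number of the maps $J_t/J_{t-1}\to J_{t+1}/J_t$ with $t>t_0$ are simultaneously isomorphisms at some point of our large set. By the claim, there is an $s$ such that $\partial_xJ_{t_0}$ has rank at most $\mu$ modulo $J_{t_0+s}$. Lemma~\ref{lemLoc} now gives $\mu\geq m$.
\end{proof}

\begin{lemma}\label{lemOne}
No linear factor of $\sigma$ over $K$ carries almost all $x_i$.
\end{lemma}
\begin{proof}
Suppose $\tau+\phi\xi$ does, and let $\theta=\partial+\phi\partial_x$. The operator $L(\theta)$ kills the periods, so $\psi L(\theta)u$ is a vector of rational functions. It is regular at each $x_i$ with $\phi(x_i)=\dot x_i$, because there $\theta$ preserves $y^{a_i}k[[y]]$. Hence its entries have $o(d)$ poles, whereas they vanish to order $n-o(d)$ at infinity. Therefore $L(\theta)u=0$.

Let $\omega_1,\dots,\omega_m$ be a basis of the periods and define $b_1,\dots,b_m$ by
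\[ \theta^j\int\eta_1=\sum_s(\partial^j\omega_s)\,b_s\qquad(0\leq j<m).\]
Then $\theta b_s=0$. The $b_s$ are multivalued meromorphic functions on $\cC$ that change by complex constants along loops in the fibers.

We claim that they have no poles on a general fiber. In local coordinates on $\cC$ we have $\theta=\partial+Q\partial_\zeta$, and $b_s$ can have a pole along $\zeta=0$ only if $Q$ has one. But then $Q\partial_\zeta b_s$ has a pole of higher order than $\partial b_s$, which contradicts $\theta b_s=0$.

So the $db_s$ restrict to holomorphic forms on the fibers, and their classes are flat. Since $\eta_1=\sum\omega_s\,db_s$, all Gauss-Manin derivatives of $\eta_1$ have type $(1,0)$. This is impossible, as they span $W$ and $W^{0,1}\neq0$.
\end{proof}

Combining (\ref{eqnRho}), Proposition~\ref{prpChar} and Lemma~\ref{lemOne} we obtain:

\begin{corollary}\label{corTwo}
Up to a scalar, $\sigma=(\tau+\phi\xi)^m(\tau+\bar\phi\xi)^m$, where $\phi\neq\bar\phi$ either both lie in $K$ or are conjugate over $K$. Each irreducible factor of $\sigma$ carries a large set of points.
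\end{corollary}

\part{The case of two characteristic directions}

\section{A Riccati equation}\label{secRic}

From now on $K'=K(\phi)$, and $\Sigma$ is the corresponding curve, of degree one or two over $\PP^1$. A bar does not denote complex conjugation; it only distinguishes the two directions. Put
\[ \theta=\partial+\phi\partial_x,\qquad\bth=\partial+\bar\phi\partial_x,\qquad\gamma=\frac{\theta\bar\phi-\bth\phi}{\phi-\bar\phi}.\]
Then $[\theta,\bth]=\gamma(\theta-\bth)$. A point of $\Sigma$ is called \emph{ordinary} if it is unramified, does not lie over $\infty$, and $\phi,\bar\phi$ take distinct finite values at it. All but $O(e+1)$ points are ordinary.

Let $D$ be the set of ordinary points that lie over some $x_i$ and at which $\phi=\dot x_i$. Define $\bar D$ in the same way using $\bar\phi$. Both sets are large, and together they contain almost all points over the $x_i$. At a point of $D$ the function $\theta\log\psi$ is regular, whereas $\bth\log\psi$ has a simple pole.

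\begin{lemma}\label{lemTrans}
There are small functions $\lambda,\bla$ such that
\[ \alpha:=\theta\log\psi+\lambda\quad\mbox{and}\quad\bal:=\bth\log\psi+\bla\]
vanish at almost all points of $D$ and of $\bar D$, respectively.
\end{lemma}
\begin{proof}
In this proof $C_1,C_2,\dots$ are constants independent of $l$. By (\ref{eqnRho}) we have $\rho_l\geq2ml-C_1$. Apply Lemma~\ref{lemCount} in degree $n-1$ and descend using $(*)$. We find that for $M<n$ the codimension of $\cN\cap\cD_l(M)$ is at most
\[ mn(2l+1)-(n-1-M)\rho_l\leq(M+1)\rho_l+C_2d.\]
Let $\sigma_1$ be the irreducible factor of $\sigma$ belonging to $\phi$. If all symbols of elements of $\cN\cap\cD_l(M)$ were divisible by $\sigma\sigma_1$, then by $(*)$ the codimension would be at least
\[ (M+1)\sum_{j\leq l}\min(j+1,2m+1)\geq(M+1)(\rho_l+l-C_3).\]
So for large $l$ and $M=\lceil C_4d/l\rceil$ there is an $R\in\cN\cap\cD_l(M)$ whose symbol contains $\tau+\phi\xi$ exactly $m$ times.

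The operator $R^{[m-1]}$ kills $\psi$, and its symbol contains $\tau+\phi\xi$ exactly once. If $j+1$ is its order, then
\[ R^{[m-1]}=(b_1\theta+b_0)\partial_x^j+\sum_{s<j}R_s(\theta)\partial_x^s,\qquad b_1\neq0.\]
All coefficients are linear combinations of those of $R$, with small functions as coefficients. Consider a point of $D$ at which they are regular and $b_1$ does not vanish. This excludes at most $2M+o(d)$ points. At such a point $\theta$ does not increase pole orders, and $\partial_x^j\psi$ is a non-zero complex multiple of $y^{-j}\psi(1+O(y))$. Moreover, $\theta y/y$ takes the same value as $\partial_x\phi$. Hence the most singular term of $R^{[m-1]}\psi=0$ shows that $\theta\log\psi+\lambda_l$ vanishes at the point, where
\[ \lambda_l=b_0/b_1-j\,\partial_x\phi,\qquad\deg\lambda_l\leq2M+o(d).\]
Since $D$ is large, the $\lambda_l$ coincide for all large $l$. Their common value $\lambda$ has the required properties. The same argument gives $\bla$.
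\end{proof}

The function $\alpha$ has a pole at almost all points of $\bar D$. So it is not small, and therefore it is transcendental over the field of small functions.

\begin{proposition}\label{prpRic}
The function $h=\alpha\bal$ is small and non-zero. There are small functions $a,\bar a$ such that
\begin{equation}\label{eqnRic} \bth\alpha+\gamma\alpha=-h/a,\qquad\theta\bal+\gamma\bal=-h/\bar a.\end{equation}
At almost all points of $D$, respectively $\bar D$, the value of $a$, respectively $\bar a$, is the corresponding exponent $a_i$.
\end{proposition}
\begin{proof}
At almost all points of $D\cup\bar D$ one factor of $h$ has a simple pole and the other vanishes. The remaining poles have total order $o(d)$, so $h$ is small.

Let $p$ and $\bar p$ be the left hand sides in (\ref{eqnRic}). Applying $[\theta,\bth]=\gamma(\theta-\bth)$ to $\log\psi$ shows that $p-\bar p$ is small. Now $p$ is regular at almost all points of $D$, and $\bar p$ at almost all points of $\bar D$. Hence both are small. At almost all points of $D$ we have
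\[ \bal=-a_i\frac{\bth y}y+O(1),\qquad\mbox{so}\quad\alpha=-\frac{hy}{a_i\bth y}+O(y^2),\]
and $p$ takes the same value as $-h/a_i$. Put $a=-h/p$, and similarly $\bar a=-h/\bar p$.
\end{proof}

\section{The exponents}\label{secExp}

If $N$ is bounded, then $a$ takes only boundedly many values on a large set and is therefore constant. To obtain a bound that is uniform in $N$ we use the Galois conjugates of $\chi$.

\begin{proposition}\label{prpConst}
The functions $a$ and $\bar a$ are constants in $(0,1)$.
\end{proposition}
\begin{proof}
The group $\Aut(\CC)$ permutes the isomorphism classes of the irreducible summands of $H_A$. Let $T\subset(\ZZ/N)^*$ be the image of the stabilizer of $W$. It has index at most $2g$.

For $t\in T$ there is an embedding $W^{\oplus r}\to H_{\chi^t}$. The exponents of $\chi^t$ are the fractional parts $\{ta_i\}$. All previous results apply to this datum or to its complex conjugate. Its form $\sigma$ also has height $o(d)$ and carries almost all $x_i$. Taking resultants with the factors of our $\sigma$, we see that the two forms are proportional. Proposition~\ref{prpRic} therefore gives a small function $a^{(t)}$ on $\Sigma$ which takes the value $\{ta_i\}$ at almost all points of $D$. (If we passed to the complex conjugate, we subtract the function obtained from $1$.)

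Write $\mathbf e(s)=\exp(2\pi\sqrt{-1}\,s)$. For $s\in\frac1N\ZZ/\ZZ$ of order $q$, let $\hat T(s)$ be the average of $\mathbf e(ts)$ over $t\in T$. Expanding in Dirichlet characters modulo $q$, whose Gauss sums have absolute value at most $\sqrt q$, we get
\[ |\hat T(s)|\leq\frac{2g\sqrt q}{\#(\ZZ/q)^*}=O(q^{-2/5}).\]
So there is a $q_0$, depending only on $g$, such that the $s$ of order greater than $q_0$ satisfy $|\hat T(s)|<1/2$ and $\sum_s|\hat T(s)|^6<1$. By Fourier inversion, every multiple of $q_0!$ in $\ZZ/N$ has the form $t_1+t_2+t_3-t_4-t_5-t_6$ with $t_j\in T$. Indeed, the $s$ of order at most $q_0$ contribute non-negative terms, and $s=0$ contributes $1$.

Let $b=100\,q_0!$ and $t\in T$, and write $b(t-1)$ in this form. The small function
\[ b(a^{(t)}-a)-(a^{(t_1)}+a^{(t_2)}+a^{(t_3)}-a^{(t_4)}-a^{(t_5)}-a^{(t_6)})\]
takes bounded integral values at almost all points of $D$, so it is constant. Hence, at almost all points of $D$, the numbers $\{ta_i\}-a_i$ lie in one interval of length $6/b$. In particular, the average of $\mathbf e((t-1)a_i)$ over $D$ has absolute value greater than $0.9$.

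This holds for every sequence of choices of $t$, hence for all $t\in T$ simultaneously. Squaring and averaging over $T$, we find that the average of $|\hat T(a_i-a_j)|$ over $D\times D$ exceeds $0.8$. So $a_i-a_j$ has order at most $q_0$ for more than half of all pairs. Therefore $a$ takes one value $a_i$ on a large set, and is constant. The proof for $\bar a$ is the same.
\end{proof}

\section{Singular solutions}\label{secSing}

We now regard $\Sigma$ as a complex surface, fibered over a finite cover of $B$. A point of $\Sigma$ over $k$ is a curve on this surface.

By (\ref{eqnRic}) and Proposition~\ref{prpConst}, the functions $\beta=\alpha/\bar a$ and $\bar\beta=\bal/a$ satisfy
\[ \bth\beta+\gamma\beta=-\beta\bar\beta=\theta\bar\beta+\gamma\bar\beta.\]
Hence near a general point there is a function $\Delta$ with $\theta\log\Delta=\beta$ and $\bth\log\Delta=\bar\beta$. It is killed by $(\bth+\gamma)\theta=(\theta+\gamma)\bth$. If $s,t$ are local coordinates with $\theta s=\bth t=0$, then this operator is a multiple of $\partial_s\partial_t$. So $\Delta=U-V$ for non-constant functions $U(s)$ and $V(t)$, and
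\begin{equation}\label{eqnUV}
\begin{gathered}
\alpha=-\bar a\,\frac{\theta V}\Delta,\qquad h=-a\bar a\,\frac{\theta V\,\bth U}{\Delta^2},\\
\lambda=\theta\log(\Delta^{\bar a}/\psi),\qquad\bla=\bth\log(\Delta^a/\psi).
\end{gathered}
\end{equation}
For $c\in\CC$ put
\[ \psi_c=\psi\,(U-c)^{-a}(V-c)^{-\bar a},\qquad\alpha_c=\alpha\,\frac{U-c}{V-c}.\]
A direct calculation shows that $(\psi_c,\alpha_c)$ solves the same system as $(\psi,\alpha)$, namely
\begin{equation}\label{eqnSys}
\begin{aligned}
\theta\psi&=(\alpha-\lambda)\psi,&\bth\psi&=(h/\alpha-\bla)\psi,\\
\theta\alpha&=(\gamma+\theta h/h)\alpha+\alpha^2/\bar a,\quad&\bth\alpha&=-\gamma\alpha-h/a.
\end{aligned}
\end{equation}
For an operator $R$ and a period $\omega$, the quotient $R(\omega\psi_c)/\psi_c$ is a rational function of $c$. So $R(\omega\psi_c)$ is zero either for all $c$ or for only finitely many.

\begin{lemma}\label{lemCorner}
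Let $\ell_1,\dots,\ell_j$ be holomorphic germs on a surface, vanishing at a point $p$ and with non-zero, pairwise independent differentials there. Let $\Phi=Q\prod\ell_i^{\nu_i}$, where $Q$ is a non-zero meromorphic germ. Suppose that $R\Phi=0$ for an operator $R$ with holomorphic coefficients.
\begin{enumerate}
\item If $\nu_1\notin\ZZ$, then $\symb R$ vanishes on the conormal bundle of $\ell_1=0$.
\item If $\nu_1,\nu_2\notin\ZZ$, then all coefficients of $\symb R$ vanish at $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take the most singular term of $R\Phi$ at a general point of $\ell_1=0$.

For (2), let $\Phi_0$ be obtained from $\Phi$ by replacing $Q$ and the $\ell_i$ by their initial forms at $p$. Rescaling the coordinates shows that $\Phi_0$ is killed by the operator with constant coefficients given by $\symb R$ at $p$. If this operator is non-zero, it is a product of directional derivatives. A directional derivative of $\Phi_0$ is again a rational function times the same product of powers of linear forms. It is non-zero, because a function that is branched along two transversal lines is not a function of one linear form. Repeating this gives a contradiction.
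\end{proof}

\begin{lemma}\label{lemKill}
Every $R\in\cN$ kills all the functions $\omega\psi_c$. Conversely, if $R\in\cD$ kills all of them, then $\sigma$ divides $\symb R$.
\end{lemma}
\begin{proof}
We extend scalars from $K$ to $K'$. Let $\cS$ be the field of small functions, and let $R$ be an operator of order at most $l$ with coefficients in $\cS$. By (\ref{eqnSys}) there are Laurent polynomials $\Lambda_j$ over $\cS$, with exponents in $[-l,l]$, such that
\[ R^{[j]}\psi=\Lambda_j(\alpha)\psi,\qquad R^{[j]}\psi_c=\Lambda_j(\alpha_c)\psi_c.\]
Since $\alpha$ is transcendental over $\cS$, we have $R\in\cA$ if and only if all $\Lambda_j$ are zero. This amounts to at most $m(2l+1)$ linear conditions over $\cS$. If they hold, then $R$ kills all $\omega\psi_c$. It also kills $w$, because the entries of $Rw$ have $o(d)$ poles and vanish to order $n-o(d)$ over $\infty$.

The $K'$-span of these operators is a left ideal $\cN_0\subset\cN$. Since $\rho_l-2ml$ is bounded, $\cN/\cN_0$ has finite dimension. So for $R\in\cN$ there is a non-zero $R'\in K'[\partial_x]$ with $R'R\in\cN_0$. Then $R(\omega\psi_c)$ satisfies an ordinary differential equation in $x$ which does not depend on $c$. If it were non-zero for general $c$, it would be branched along the moving curve $U=c$. This is impossible, and the first statement follows.

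Conversely, if $R$ kills all $\omega\psi_c$, then $R^{[j]}\psi_c=0$ for $j<m$. By Lemma~\ref{lemCorner}(1), each $\partial_\tau^j\symb R$ with $j<m$ vanishes at $(1,-\phi)$ and at $(1,-\bar\phi)$.
\end{proof}

\section{End of the proof}\label{secEnd}

So far we have compared degrees with $d$. We now compare them with
\[ \epsilon:=1+e+\deg h+\deg\lambda+\deg\bla.\]

\begin{lemma}\label{lemSmall}
There is an $S\in\cA$ such that $\sigma$ does not divide $\symb S$ and $Sw$ is a polynomial vector of degree $O(\epsilon)$. Moreover, $\epsilon\to\infty$.
\end{lemma}
\begin{proof}
The functions on $\Sigma$ of degree $O(\epsilon)$ form a differential subfield $\cS_0\subset\cS$, which contains the coefficients of (\ref{eqnSys}). Consider pairs $(S_1,S_2)$ of operators over $\cS_0$ of order at most $l$. By (\ref{eqnSys}), the condition $\alpha S_1+S_2\in\cA$ amounts to at most $m(2l+2)$ linear equations over $\cS_0$.

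Suppose that for each non-zero solution both components of its part of highest order were divisible by $\sigma$. Then the space of solutions would have codimension at least $2\sum_{j\leq l}\min(j+1,2m)$. This is false for large $l$. Since $\alpha\notin\cS_0$, we find $S'=\alpha S_1+S_2\in\cA$ whose symbol is not divisible by $\sigma$. In particular $S'w\neq0$.

Let $\delta\in\{1,2\}$ be the degree of $\Sigma\to\PP^1$. Apart from poles of total order $O(\epsilon)$, the poles of $\alpha$ and $\bal$ are simple and lie over the $x_i$. A common pole is a pole of $h$. Hence $\deg\alpha+\deg\bal\leq\delta d+O(\epsilon)$. Since $\alpha\bal=h$, the two degrees differ by $O(\epsilon)$. By (\ref{eqnHalf}) we get
\[ \deg\alpha\leq\delta n+O(\epsilon).\]
By Lemma~\ref{lemInt}, the poles of $S'w$ come only from the coefficients of $S'$, and the derivatives of $w$ vanish on a divisor of degree $\delta n$ over $\infty$. So the entries of $S'w$ are sections of one line bundle of degree $O(\epsilon)$. After dividing $S'$ by a non-zero entry of $S'w$, they have a common polar divisor of degree $O(\epsilon)$.

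If $\delta=2$, write $S'=S''+\phi S'''$ with $S'',S'''$ defined over $K$. Both lie in $\cA$. Taking traces shows that the entries of $S''w$ and $S'''w$ have a common polar divisor of degree $O(\epsilon)$. The symbol of one of these two operators is not divisible by $\sigma$. In either case we obtain $S$ by clearing denominators.

If $\epsilon$ were bounded, then $\partial_x^jS\in\cN$ for some $j$. This is impossible because $\sigma$ is prime to $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmDatum}]
Fix $S$ as in Lemma~\ref{lemSmall}. All implied constants below are independent of $l$. For $R\in\cD_l(M)$, the vector $RSw$ is polynomial of degree at most $M+O(\epsilon)$, and it lies in a fixed $K$-vector space of dimension $O(l)$. By $(*)$, for each large $l$ there is a non-zero $R\in\cD_l(M)$ with
\begin{equation}\label{eqnM} RS\in\cN,\qquad M=O(\epsilon/l+1).\end{equation}
By Lemma~\ref{lemKill} there is a period $\omega$ such that $\Phi_c=S(\omega\psi_c)$ is non-zero for all but finitely many $c$, and we have $R\Phi_c=0$. We will deduce that
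\begin{equation}\label{eqnEps} \epsilon=O(M+1).\end{equation}
For large $l$, (\ref{eqnM}) and (\ref{eqnEps}) contradict $\epsilon\to\infty$, and this will finish the proof.

\emph{The height of $\sigma$.} The function $\Phi_c$ is branched along $U=c$ and along $V=c$. By Lemma~\ref{lemCorner}(1), $\symb R$ is divisible by $(\tau+\phi\xi)(\tau+\bar\phi\xi)$. Hence $e\leq mM$.

\emph{Points that are not ordinary.} By (\ref{eqnRic}) we have
\[ \bal=-a(\bth\log\alpha+\gamma),\qquad\alpha=-\bar a(\theta\log\bal+\gamma).\]
The pole order of a logarithmic derivative exceeds that of the derivation by at most one. So the poles of $\alpha$, $\bal$, $\theta\log\psi$ and $\bth\log\psi$ at the non-ordinary points have total order $O(e+1)$. The same then holds for $h$, $\lambda$ and $\bla$.

\emph{Ordinary points.} Let $\Gamma$ be the curve on the surface that corresponds to an ordinary point, and let $p$ be a general point of $\Gamma$. Along $\Gamma$ the function $\psi$ has an exponent $-a_0$, where $a_0=a_i$ if $\Gamma$ lies over $x_i$ and $a_0=0$ otherwise. Choose coordinates $s,t$ at $p$ with $\theta s=\bth t=0$. By symmetry we may assume that $t$ is a coordinate on $\Gamma$.

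Take a small bidisc around $p$ that contains a disc $s=s_0$ disjoint from $\Gamma$. Continue $U$, $V$ and $\Phi_c$ analytically to this disc. Then $V(t)$ is holomorphic on the bidisc. By the first formula in (\ref{eqnUV}), $\Delta$ and $U$ are meromorphic on it. After moving $p$ along $\Gamma$ we have $dV\neq0$ at $p$. Put $c=V(p)$; we may assume $\Phi_c\neq0$. The curve $V=c$ is transversal to $\Gamma$, and $\Phi_c$ is branched along it. Since $\theta\Delta=-\theta V$ does not vanish at $p$, there are three cases. In each of them we use (\ref{eqnUV}).

\begin{enumerate}
\item \emph{$\Delta$ has a simple zero along $\Gamma$.} Then $U=c$ also passes through $p$, transversally to $\Gamma$ and to $V=c$, and $\Phi_c$ is branched along it. The function $h$ has a double pole. We call $\Gamma$ \emph{bad}.
\item \emph{$\Delta$ is a unit.} Then $h$ is regular. If $a_0=0$, then so are $\lambda$ and $\bla$. If $a_0\neq0$, then $\Phi_c$ is branched along $\Gamma$, and we call $\Gamma$ bad.
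\item \emph{$\Delta$ has a pole of order $j\geq1$ along $\Gamma$.} Then $s$ is constant on $\Gamma$, the vector field $\theta$ is tangent to $\Gamma$, and $h$ vanishes to order $j-1$. If $j=1$ and $a_0=a$, then $\lambda$ and $\bla$ are regular. If $j=1$ and $a_0\neq a$, then $\psi_c$ has the non-integral exponent $a-a_0$ along $\Gamma$, and we call $\Gamma$ bad.
\end{enumerate}

If $\Gamma$ is bad, then by Lemma~\ref{lemCorner}(2) all coefficients of $\symb R$ vanish on $\Gamma$. These are polynomials of degree at most $M$, so there are at most $2M$ bad points. At ordinary points $h$ has at most double poles, and only at bad ones. Hence $\deg h=O(M+1)$. At ordinary points $\lambda$ and $\bla$ have at most simple poles, and only at bad points or at zeros of $h$. Hence their degrees are $O(M+1)$ as well. This proves (\ref{eqnEps}).
\end{proof}

\part{Applications}

\section{Twists, Jacobians and rational curves}\label{secApp}

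\begin{corollary}\label{corJac}
Let $A$ be a transcendental abelian variety of dimension $g$.
\begin{enumerate}
\item Every non-trivial quadratic twist of $A$ over $\CC(x)$ has rank at most $c(g)$.
\item If $C\to\PP^1$ is an abelian cover with group $G$ and $A^s$ is an isogeny factor of $J(C)$, then $s\leq c(g)\,\#G$, whatever the genus of $C$.
\end{enumerate}
\end{corollary}
\begin{proof}
The rank in (1) is the multiplicity of a quadratic character. In (2) we have $s\leq\rank\Hom(J(C),A)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corRat}]
The normalization $C$ of the curve is a Galois cover of $\PP^1$ whose group is a subquotient of $G$. Since $A$ is simple, the image of $J(C)$ in $A^r$ is isogenous to some $A^s$. Now apply Corollary~\ref{corJac}(2).
\end{proof}

Finally, we state Honda's inequality in its arithmetic form and in any number of variables.

\begin{corollary}
Let $k_0\subset\CC$ be a finitely generated field, and let $A$ be an abelian variety of dimension $g$ over $k_0$ such that $A_\CC$ is transcendental. Let $F$ be a finite abelian extension of $k_0(t_1,\dots,t_s)$ in which $k_0$ is algebraically closed. Then
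\[ \rank A(F)\leq\rank A(k_0)+c(g)\,[F:k_0(t_1,\dots,t_s)].\]
\end{corollary}
\begin{proof}
Let $Y\to\PP^s$ be the corresponding abelian cover over $\CC$. By Bertini's theorem the preimage of a general line is an irreducible abelian cover $C\to\PP^1$ with the same group. Two general points of $Y$ lie on such a curve, so a non-constant rational map $Y\dashrightarrow A$ is non-constant on a general $C$. For very general $C$ the countable group $A(F)/A(k_0)$ therefore embeds in $A(\CC(C))/A(\CC)$, and Theorem~\ref{thmMain} applies.
\end{proof}

\end{document}
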